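\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\title[The size of consecutive prime biases]{The maximal size of consecutive prime biases and of sums of sawtooth functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\pmod}[1]{\,\left(\text{mod }#1\right)}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathcal{P}}

\begin{document}

\begin{abstract}
The secondary term in the conjecture of Lemke Oliver and Soundararajan on consecutive primes $\pmod q$ is governed by a function $C(k)$, whose maximum they placed between about $\frac{e^\gamma}{4}\log\log q$ and $(\log q)^{2/3+o(1)}$. We show that the maximum is at least $\frac{e^\gamma}{2}\log\log q-O(1)$, as they predicted, and that it is $O((\log\log q)^2\log\log\log q)$. The same bounds hold for the Fourier transform of Dedekind sums. Our method also shows that the error terms in the sums of $\phi(n)$ and $\sigma(n)$ up to $x$ are $O(x(\log\log x)^2\log\log\log x)$, which removes the power $(\log x)^{2/3}$ from the estimates of Walfisz.
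\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $q$ be a large prime, and let $a$ and $b$ be reduced residue classes $\pmod q$. Write $\pi(x;q,(a,b))$ for the number of primes up to $x$ that lie in the class $a$ and are followed by a prime in the class $b$. Lemke Oliver and Soundararajan \cite{LOS16} conjectured that
\[
\pi(x;q,(a,b))=\frac{\mathrm{li}(x)}{\phi(q)^2}\Big(1+c_1(q;(a,b))\frac{\log\log x}{\log x}+\frac{c_2(q;(a,b))}{\log x}+O((\log x)^{-7/4})\Big).
\]
The constant $c_1$ only records whether $a\equiv b$, so the patterns with $a\not\equiv b$ are told apart by $c_2$. For these patterns they showed in \cite{LOS} that $c_2(q;(a,b))/q=C(b-a)+O((\log q)^2/\sqrt q)$, where
\[
C(k)=\frac1{\phi(q)}\sum_{\chi\ne\chi_0\pmod q}\overline{\chi(k)}L(0,\chi)L(1,\chi)\prod_{p\neq q}\Big(1-\frac{(1-\chi(p))^2}{(p-1)^2}\Big).
\]
This is a real, odd function of $k$. Theorem 1.1 of \cite{LOS} gives it a limiting distribution, and states that
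\begin{equation}\label{old}
\Big(\frac{e^\gamma}{4}-\epsilon\Big)\log\log q\le \max_k C(k)\ll(\log q)^{\frac23}(\log\log q)^2.
\end{equation}
It is conjectured there that the maximum is $(\frac{e^\gamma}{2}+o(1))\log\log q$. We prove the lower bound in this conjecture, and remove the power of $\log q$ from the upper bound.

\begin{theorem}\label{thm1}
Let $q$ be a large prime.

(1) For every $k\not\equiv0\pmod q$,
\[
C(k)\ll(\log\log q)^2\log\log\log q.
\]

(2) There is an absolute constant $A$ such that, whenever $0\le x\le\log\log q-A$,
\[
\frac1q\#\{k\pmod q:\ C(k)\ge\tfrac{e^\gamma}{2}x\}\ge\exp(-Ae^x).
\]

(3) For some $k\pmod q$,
\[
-C(-k)=C(k)\ge\frac{e^\gamma}{2}\log\log q-O(1).
\]
\end{theorem}

Part 1 is our main result, and we know of no earlier improvement on \eqref{old}. It falls short of the conjectured upper bound by a factor $\log\log q\,\log\log\log q$, and that half of the conjecture remains open. In part 2 the new feature is the range. The lower bound $\exp(-Ae^x\log x)$ is proved in \cite{LOS} for $e\le x\le(\frac12-\epsilon)\log\log q$, with a remark that the factor $\log x$ can be removed.

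Two other objects are studied in \cite{LOS}, and our results extend to both. Throughout we write $\psi(t)=\{t\}-\frac12$ and $e(t)=e^{2\pi it}$. The first object is the Fourier transform of the Dedekind sums,
\[
\widehat s_q(t)=\frac1q\sum_{a=1}^{q-1}s_q(a)e\Big(\frac{at}q\Big),\qquad\text{where}\qquad s_q(a)=\sum_{u=1}^{q-1}\psi\Big(\frac uq\Big)\psi\Big(\frac{au}q\Big).
\]
The analogue of \eqref{old} for it is contained in \cite[Theorem 1.2]{LOS}.

\begin{theorem}\label{thm2}
All three parts of Theorem \ref{thm1} hold with $\pi i\,\widehat s_q(k)$ in place of $C(k)$.
\end{theorem}

The second is the error term $R(x)=\sum_{n\le x}\phi(n)-3x^2/\pi^2$. Walfisz \cite{Wal} proved that $R(x)\ll x(\log x)^{2/3}(\log\log x)^{4/3}$. Liu \cite{Liu} lowered the last exponent to $1/3$, and Suzuki \cite{Suz} extended Liu's bound to a wide class of arithmetic functions. Montgomery \cite{Mon} conjectured that $R(x)\ll x\log\log x$. For the sum of the divisor function $\sigma(n)$, Walfisz obtained the error term $O(x(\log x)^{2/3})$, which has remained the record (see \cite{BD}).

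\begin{theorem}\label{thm3}
For large $x$ we have
\begin{align*}
\sum_{n\le x}\phi(n)&=\frac{3}{\pi^2}x^2+O\big(x(\log\log x)^2\log\log\log x\big),\\
\sum_{n\le x}\sigma(n)&=\frac{\pi^2}{12}x^2+O\big(x(\log\log x)^2\log\log\log x\big).
\end{align*}
\end{theorem}

The second error term cannot be $o(x\log\log x)$, since $\sigma(n)\gg n\log\log n$ infinitely often. All our upper bounds come from the following estimate, in which $\overline n$ is the inverse of $n\pmod q$.

\begin{theorem}\label{thm4}
Let $g$ be a multiplicative function with $|g(n)|\le1$ for all $n$.

(1) If $q$ is a large prime, $q\nmid a$ and $N\le q^8$, then
\[
\sum_{\substack{n\le N\\(n,q)=1}}\frac{g(n)}{n}\psi\Big(\frac{a\overline n}{q}\Big)\ll(\log\log q)^2\log\log\log q.
\]

(2) If $x$ is large and $N\le x$, then
\[
\sum_{n\le N}\frac{g(n)}{n}\psi\Big(\frac xn\Big)\ll(\log\log x)^2\log\log\log x.
\]
The implied constants are absolute.
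\end{theorem}

The exponent $2/3$ in earlier work reflects the shortest sums that could be estimated. Karatsuba's method for $\sum e(a\overline n/q)$ (see \cite{Kar,BG,Kor}) needs sums of length beyond $\exp((\log q)^{2/3})$, and Vinogradov's method for $\sum e(x/n)$ has the same threshold. We use neither method.

To describe the argument, consider part 2. Write $n=dpm$, where $p$ is a prime, $m$ has small prime factors and $d$ has large ones. The sum over $m$ is essentially a function of $p$ and the integer $z=\lfloor x/d\rfloor$. We replace it by a weighted sum over the divisors of a random, fairly small number $L$. Once $z\pmod L$ is fixed, a moment calculation shows that this sum is large only when $z$ lies in a sparse set of classes $\pmod p$. By the larger sieve, very few integers $z\le x$ can lie in such a set for many $p$.

The sieve is due to Gallagher \cite{Gal}, and the moment calculation adapts Sections 3 and 4 of \cite{LOS}. Splitting off a prime factor to handle multiplicative coefficients is familiar from Montgomery and Vaughan \cite{MV}. Approximation by random sampling is also a standard device; see for instance Croot and Sisask \cite{CS}. We obtain no cancellation in the variables $d$ and $p$, and each of them costs a factor $\log\log x$. This is why we do not reach the conjectured bounds.

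\subsection*{Organization} Section \ref{sec:first} collects what we need from \cite{LOS} and proves two lemmas. The sampling and sieving argument is in Section \ref{sec:key}, and Theorem \ref{thm4} follows in Section \ref{sec:four}. We deduce Theorems \ref{thm1} and \ref{thm2} in Section \ref{sec:one}, and Theorem \ref{thm3} in Section \ref{sec:three}.

\section{First steps}\label{sec:first}

The letters $p$ and $r$ denote primes. We write $P^-(n)$ for the least prime factor of $n$, with $P^-(1)=\infty$, and $t_+=\max(t,0)$. Given $P$, we let $\PP$ be the set of primes in $(P,2P]$.

Let $b(n)$ be the multiplicative function supported on odd square-free integers with $b(p)=1/(p-2)$ for odd $p$. Comparing Euler factors shows that
\begin{equation}\label{conv}
b(n)=\sum_{uv=n}\frac{h(u)}{v}\qquad\text{for a function $h$ with}\qquad\sum_{u=1}^\infty|h(u)|<\infty.
\end{equation}
Put $\mathfrak S=2\prod_{p\ne2,q}(1-(p-1)^{-2})$. To treat Theorems \ref{thm1} and \ref{thm2} together, we set
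\[
\text{either}\quad F(k)=C(2k),\ \ \beta(n)=\mathfrak S\,b(n),\qquad\text{or}\quad F(k)=\pi i\,\widehat s_q(-k),\ \ \beta(n)=1/n.
\]
The next statement is contained in Lemmas 2.1--2.3 of \cite{LOS}.

\begin{lemma}\label{lem:LOS}
For $q\nmid k$ let $F_N(k)=-\sum_{n\le N,\,(n,q)=1}\beta(n)\psi(k\overline n/q)$. Then $F(k)=F_{q^8}(k)+O(1)$. Moreover, for $1\le B<q$,
\[
\sum_{k=1}^{q-1}|F(k)-F_B(k)|^2\ll_\epsilon qB^{-1+\epsilon}.
\]
\end{lemma}

If $Z$ is an integer and $0\le\eta<1$, then $\psi((Z+\eta)/n)=\psi(Z/n)+\eta/n$ for every natural number $n$. In particular
\begin{equation}\label{floor}
\psi\Big(\frac{x}{dn}\Big)=\psi\Big(\frac{\lfloor x/d\rfloor}{n}\Big)+O\Big(\frac1n\Big).
\end{equation}
There is a similar formula $\pmod q$. Fix a positive integer $\lambda_q$ with $\lambda_qq\equiv-1\pmod{(q-1)!}$, and note that it has no prime factor below $q$. If $n\mid(q-1)!$, then $(\lambda_qq+1)/n$ is an inverse of $n\pmod q$. Hence for integers $0\le z<q$,
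\begin{equation}\label{recip}
\psi\Big(\frac{z\overline n}{q}\Big)=\psi\Big(\frac{\lambda_qz+z/q}{n}\Big)=\psi\Big(\frac{\lambda_qz}{n}\Big)+O\Big(\frac1n\Big).
\end{equation}

For a tuple $\mathbf m=(m_1,\dots,m_\ell)$ of natural numbers, define as in \cite{LOS}
\[
\mathcal B(\mathbf m)=\frac{1}{m_1\cdots m_\ell}\int_0^{m_1\cdots m_\ell}\prod_{i=1}^\ell\psi(t/m_i)\,dt.
\]
When the $m_i$ are square-free, part 3 of \cite[Proposition 3.1]{LOS} gives
\begin{equation}\label{Bbound}
|\mathcal B(\mathbf m)|\le\prod_{r\text{ divides exactly one }m_i}\frac1r.
\end{equation}
The following variant of \cite[Proposition 3.2]{LOS} allows the $m_i$ to be much larger than the modulus, at the price of an average over the modulus.

\begin{lemma}\label{lem:corr}
Let $P\ge3$ and $\ell\ge2$. There are numbers $E_p(\mathbf m)\ge0$, for $p\in\PP$, such that
\[
\sum_{p\in\PP}E_p(\mathbf m)\ll(\log P)^\ell\log(\ell Pm_1\cdots m_\ell),
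\]
with an absolute implied constant, and such that
\[
\Big|\frac1p\sum_{j\pmod p}\prod_{i=1}^\ell\psi\Big(\frac{\xi+jM}{pm_i}\Big)-\mathcal B(\mathbf m)\Big|\le E_p(\mathbf m)
\]
for every integer $\xi$ and every common multiple $M$ of the $m_i$ with $p\nmid M$.
\end{lemma}

\begin{proof}
Let $J=\lfloor P\rfloor$, and let $\psi_J(t)=\sum_{0<|k|\le J}\gamma_ke(kt)$ be the Fej\'er mean of $\psi$. Then $|\gamma_k|\le1/(2\pi|k|)$ and $|\psi_J|\le\frac12$, and also $|\psi_J(t)-\psi(t)|\ll\min(1,1/(J\Vert t\Vert))$. As $j$ varies, $(\xi+jM)/(pm_i)$ runs through $p$ equally spaced points $\pmod 1$. So replacing $\psi$ by $\psi_J$, one factor at a time, changes the average over $j$ by $\ll\ell\,2^{-\ell}(\log P)/P\ll(\log P)/P$. The same is true of the integral defining $\mathcal B(\mathbf m)$.

Put $\nu(\mathbf k)=m_1\cdots m_\ell\sum_ik_i/m_i$, which is an integer. After the replacement, the average over $j$ equals
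\[
\sum_{\substack{0<|k_1|,\dots,|k_\ell|\le J\\p\mid\nu(\mathbf k)}}\gamma_{k_1}\cdots\gamma_{k_\ell}\,e\Big(\frac\xi p\sum_{i}\frac{k_i}{m_i}\Big),
\]
and the integral equals the part of this sum with $\nu(\mathbf k)=0$. We may therefore take
\[
E_p(\mathbf m)=O\Big(\frac{\log P}{P}\Big)+\sum_{\nu(\mathbf k)\ne0,\ p\mid\nu(\mathbf k)}|\gamma_{k_1}\cdots\gamma_{k_\ell}|.
\]
A non-zero $\nu(\mathbf k)$ is divisible by at most $\log(\ell Pm_1\cdots m_\ell)$ primes of $\PP$, and $\sum_k|\gamma_k|\le\log P$. The lemma follows.
\end{proof}

We use the larger sieve \cite{Gal} in the following form.

\begin{lemma}\label{lem:sieve}
Let $P$ be large, $H\ge P$ and $0<\delta\le1$. For each $p\in\PP$ let $\Omega_p$ be a set of at most $\rho p$ residue classes $\pmod p$, where $0<\rho\le\delta^2/(8\log H)$. Then at most $P$ integers in $[0,H]$ lie in $\Omega_p$ for $\delta|\PP|$ or more primes $p\in\PP$.
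\end{lemma}

\begin{proof}
Suppose there are $K$ such integers, and that $K_p$ of them lie in $\Omega_p$. Count the triples $(z,z',p)$ in which $z,z'$ are among these integers, $p\in\PP$ and $z\equiv z'\pmod p$. By Cauchy--Schwarz, and since $|\PP|\ge P/(2\log P)$, their number is at least
\[
\sum_{p\in\PP}\frac{K_p^2}{2\rho P}\ge\frac{(\delta K|\PP|)^2}{2\rho P|\PP|}\ge2K^2\frac{\log H}{\log P}.
\]
A non-zero difference $z-z'$ has at most $\log H/\log P$ prime factors in $\PP$, so the number of triples is at most $K|\PP|+K^2\log H/\log P$. Hence $K\le|\PP|\le P$.
\end{proof}

\section{A key estimate}\label{sec:key}

Let $H$ be large, and put
\[
\ell=2\lceil15\log\log H\rceil,\qquad y=\ell^{10\ell},\qquad V_0=y^{\kappa\ell},
\]
where $\kappa\ge10$ is an absolute constant chosen below. Given $V$ with $V_0\le V\le H$, set
\[
U=V^{1/(\kappa\ell)},\qquad\text{so that}\qquad y\le U\le V^{1/10}.
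\]
Let $\mathcal M_p$ be the set of square-free $m$ whose prime factors $r$ all satisfy $r<p$ and $r\le U$.

\begin{proposition}\label{prop:key}
Let $y\le P\le V^{1/10}$, and let $\lambda$ be a positive integer with no prime factor in $\PP$. Given complex numbers $\alpha(p,m)$ of modulus at most $1$, put
\[
G(z,p)=\sum_{m\in\mathcal M_p}\frac{\alpha(p,m)}{m}\psi\Big(\frac{\lambda z}{pm}\Big).
\]
Let $z$ be a random integer in $[0,H]$ that takes each value with probability at most $2V^{-1/2}$. Let $p$ be chosen uniformly from $\PP$, independently of $z$. Then, for an absolute constant $A_1$,
\[
\E\big(|G(z,p)|-A_1\log\ell\big)_+\ll(\log H)^{-2}.
\]
\end{proposition}

We begin by thinning out the primes. For $r\le U$ let
\[
w_r=\max\Big(\frac1r,\ \frac1\ell\sqrt{\frac{\log r}{\log U}}\Big),
\]
and put $w(m)=\prod_{r\mid m}w_r$. Thus $w_r=1/r$ for $r\le\ell$, and $w_r\le1/\ell$ for $r>\ell$. Since $\sum_{r\le U}\sqrt{\log r}/r\ll\sqrt{\log U}$, we have
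\begin{equation}\label{wsums}
\sum_{\ell<r\le U}\frac{w_r}{r}\ll\frac1\ell\qquad\text{and}\qquad\sum_{r\le U}\frac{\log r}{rw_r}\ll\ell\log U,
\end{equation}
with implied constants independent of $\kappa$.

Keep each prime $r\le U$ with probability $1/(rw_r)$, independently of the other primes and of $z$ and $p$. Let $L$ be the product of the primes kept, and $L_p$ the product of those below $p$. Define
\[
G_L(z,p)=\sum_{m\mid L_p}w(m)\alpha(p,m)\psi\Big(\frac{\lambda z}{pm}\Big).
\]
A number $m\in\mathcal M_p$ divides $L_p$ with probability $1/(mw(m))$. So for fixed $z$ and $p$, the mean of $G_L(z,p)$ over $L$ is $G(z,p)$. Further, $|G_L(z,p)|\le W$ where $W=\prod_{r\mid L}(1+w_r)$, and
\begin{equation}\label{W}
\E W^2=\prod_{r\le U}\Big(1+\frac{2+w_r}{r}\Big)\ll(\log H)^2.
\end{equation}

The number $L$ is rarely large. Using $e^t-1\le2t$ for $0\le t\le1$ and \eqref{wsums}, we find
\[
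\E L^{1/\log U}\le\prod_{r\le U}\Big(1+\frac{2\log r}{rw_r\log U}\Big)\le e^{O(\ell)}.
\]
Since $(V^{1/10})^{1/\log U}=e^{\kappa\ell/10}$, we may fix $\kappa$ so large that
\begin{equation}\label{Lsmall}
\mathbb P(L>V^{1/10})\le e^{-\ell}.
\end{equation}

\begin{lemma}\label{lem:moment}
There are numbers $M(p,L)\ge0$ such that, whenever $L\le V^{1/10}$, $p\in\PP$ and $\xi$ is an integer,
\begin{equation}\label{moment}
\frac1p\sum_{j\pmod p}|G_L(\xi+jL_p,p)|^\ell\le M(p,L).
\end{equation}
Their mean over $p$ and $L$ is at most $(A_0\log\ell)^\ell$, for an absolute constant $A_0$.
\end{lemma}

\begin{proof}
Put $M(p,L)=0$ if $L>V^{1/10}$. Otherwise let $L'$ be the product of the kept primes up to $2P$, and put
\[
M(p,L)=\sum_{m_1,\dots,m_\ell\mid L'}w(m_1)\cdots w(m_\ell)\big(|\mathcal B(\mathbf m)|+E_p(\mathbf m)\big).
\]
To obtain \eqref{moment}, expand the $\ell$-th power (recall that $\ell$ is even) and apply Lemma \ref{lem:corr} with the common multiple $\lambda L_p$.

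By \eqref{Bbound}, the terms $|\mathcal B(\mathbf m)|$ contribute at most
\[
\prod_{r\mid L}\Big(1+\frac{\ell w_r}{r}+\sum_{j=2}^\ell\binom\ell jw_r^j\Big).
\]
For $r\le\ell$ the factor is at most $(1+1/r)^\ell$. For $r>\ell$ the sum over $j$ is at most $\ell^2w_r^2$, because $\ell w_r\le1$. By Mertens's theorem and \eqref{wsums}, the mean of the product over $L$ is at most
\[
\prod_{r\le\ell}\Big(1+\frac1r\Big)^\ell\prod_{\ell<r\le U}\Big(1+\frac{\ell}{r^2}+\frac{\ell^2w_r}{r}\Big)\le e^{O(\ell)}(\log\ell)^\ell.
\]

For the terms $E_p(\mathbf m)$ we first average over $p$. As every $m_i$ is at most $H$, Lemma \ref{lem:corr} bounds this average by
\[
\ll\frac{(\log P)^{\ell+1}\,\ell\log H}{P}\prod_{r\mid L'}(1+w_r)^\ell.
\]
For $r>\ell$ we have $(1+w_r)^\ell-1\le2\ell w_r$. So the mean over $L$ of the last product is at most $\prod_{r\le2P}e^{2\ell/r}\le(\log P)^{3\ell}$. Since $\ell\log H\le e^\ell\le(\log P)^{\ell-1}$, these terms contribute $\ll(\log P)^{5\ell}/P$. This is at most $1$ for $P\ge y$.
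\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $\Lambda=eA_0\log\ell$ and $\delta=(\log H)^{-6}$. We first show that
\begin{equation}\label{prob}
\mathbb P\big(|G_L(z,p)|>\Lambda\big)\ll\delta,
\end{equation}
where $L$, $z$ and $p$ are all random. Call $p$ \emph{regular} for $L$ if $M(p,L)\le e^{-\ell/2}\Lambda^\ell$. By Lemma \ref{lem:moment} and Markov's inequality, $p$ fails to be regular with probability at most $e^{-\ell/2}$.

Fix $L\le V^{1/10}$. Call an integer $z\in[0,H]$ \emph{exceptional} if $|G_L(z,p)|>\Lambda$ for at least $\delta|\PP|$ regular primes $p\in\PP$. Consider one residue class $\xi\pmod L$. The function $G_L(z,p)$ depends only on $z\pmod{pL_p}$, so for $z\equiv\xi\pmod{L_p}$ it is a function of $z\pmod p$. For regular $p$, let $\Omega_p$ be the set of classes $\pmod p$ on which this function exceeds $\Lambda$ in modulus. For the other $p$, let $\Omega_p$ be empty. By \eqref{moment} we have $|\Omega_p|\le e^{-\ell/2}p$, and
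\[
e^{-\ell/2}\le(\log H)^{-15}\le\delta^2/(8\log H).
\]
Lemma \ref{lem:sieve} now shows that the class $\xi\pmod L$ contains at most $P$ exceptional integers.

Thus there are at most $LP\le V^{1/5}$ exceptional integers in all, and the random integer $z$ is one of them with probability at most $2V^{-3/10}$. Together with \eqref{Lsmall}, this bounds the probability in \eqref{prob} by
\[
e^{-\ell}+e^{-\ell/2}+2V^{-3/10}+\delta\ll\delta.
\]

The function $t\mapsto(|t|-\Lambda)_+$ is convex. So by Jensen's inequality, Cauchy--Schwarz, \eqref{W} and \eqref{prob},
\[
\E\big(|G(z,p)|-\Lambda\big)_+\le\E\big(|G_L(z,p)|-\Lambda\big)_+\le(\E W^2)^{\frac12}\,\mathbb P\big(|G_L(z,p)|>\Lambda\big)^{\frac12}\ll(\log H)^{-2}.
\]
This is the proposition, with $A_1=eA_0$.
\end{proof}

\section{Proof of Theorem \ref{thm4}}\label{sec:four}

We keep the notation of Section \ref{sec:key} and treat both parts together.

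In \emph{case I} we take $H=q$ and $\theta(n)=a\overline n/q$, and we redefine $g$ to vanish on multiples of $q$. We put $\lambda=\lambda_q$, and let $z_d\in[0,q)$ be congruent to $a\overline d\pmod q$, with $z_d=0$ if $q\mid d$.

In \emph{case II} we take $\theta(n)=x/n$, where $x$ is any number in $[1,H]$. We put $\lambda=1$ and $z_d=\lfloor x/d\rfloor$.

\begin{proposition}\label{prop:range}
Let $g$ be multiplicative, bounded by $1$ in modulus, and supported on square-free integers. Suppose that $V_0\le V\le H$ and $V\le N<N'\le NV$. In case II suppose also that $N'\le x/V$. Then
\[
\sum_{N<n\le N'}\frac{g(n)}{n}\psi(\theta(n))\ll\ell\log\ell.
\]
\end{proposition}

\begin{proof}
The standard upper bound sieve gives, for $X>0$ and $2\le Y\le V$,
\begin{equation}\label{rough}
\sum_{\substack{X<d\le XV^3\\P^-(d)>Y}}\frac1d\ll\frac{\log V}{\log Y}.
\end{equation}
An integer with no prime factor in $(y,V^{1/10}]$ is the product of a $y$-smooth number and a number $d$ with $P^-(d)>V^{1/10}$. By \eqref{rough}, such integers contribute $\ll\log y\ll\ell\log\ell$.

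Let $\mathcal D$ be the set of pairs $(d,p)$ satisfying one of the conditions
\begin{itemize}
\item[(a)] $U<p\le V^{1/10}$ and $P^-(d)>p$;
\item[(b)] $y<p\le U$ and $P^-(d)>V^{1/10}$.
\end{itemize}
Every remaining square-free $n$ can be written in exactly one way as $dpm$ with $(d,p)\in\mathcal D$ and $m\in\mathcal M_p$. Indeed, $p$ must be the least prime factor of $n$ in $(U,V^{1/10}]$ if there is one, and otherwise the largest prime factor of $n$ up to $U$. The three factors are pairwise coprime, so $g(n)=g(d)g(p)g(m)$.

Put $D_0=N/V^{1/2}$, so that $D_0\ge V^{1/2}$. If $d\le D_0$ then $m>V^{1/10}$. For each $m$ the sum of $1/(dp)$ is at most $1+\log V$. By Rankin's trick with exponent $1/\log U$, the terms with $d\le D_0$ therefore contribute
\[
\ll(\log V)\,e^{-\kappa\ell/10}\prod_{r\le U}\Big(1+\frac er\Big)\ll1.
\]

Split the other $d$ into intervals $(D,2D]$ with $D=2^jD_0<N'$. There are $O(\log V)$ of these. In each one, replace the condition $N<dpm\le N'$ by $N<Dpm\le N'$. This only affects integers $n$ in $(N,2N]\cup(N',2N']$, and so changes our sum by $O(1)$.

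For a given $D$, let $\alpha(p,m)=g(m)$ if $N<Dpm\le N'$ and $\alpha(p,m)=0$ otherwise. Write $G^{(D)}$ for the corresponding function in Proposition \ref{prop:key}. By \eqref{recip} in case I (where we may assume $q\nmid d$), and by \eqref{floor} in case II,
\[
\sum_{m\in\mathcal M_p}\frac{\alpha(p,m)}{m}\psi(\theta(dpm))=G^{(D)}(z_d,p)+O(1/p).
\]
It remains to bound
\begin{equation}\label{remain}
\sum_D\ \sum_{\substack{(d,p)\in\mathcal D\\D<d\le2D}}\frac{|G^{(D)}(z_d,p)|+1}{dp}.
\end{equation}
We use $|G^{(D)}|\le A_1\log\ell+(|G^{(D)}|-A_1\log\ell)_+$.

In (a) the product $dp$ determines the pair, lies in $(D_0,D_0V^3]$, and has no prime factor up to $U$. So by \eqref{rough} the sum of $1/(dp)$ over these pairs is $\ll\log V/\log U\ll\ell$. In (b), by \eqref{rough} again, the sum is $\ll\sum_{p\le U}1/p\ll\ell$. Hence the term $A_1\log\ell+1$ contributes $O(\ell\log\ell)$ to \eqref{remain}.

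In the other term we drop the conditions defining $\mathcal D$, and split the primes $p$ into intervals $(P,2P]$ with $P=2^jy\le V^{1/10}$. The map $d\mapsto z_d$ on $(D,2D]$ takes each value at most $1+D/q$ times in case I, and at most $1+4D^2/x$ times in case II. Both numbers are at most $1+4D/V$, since $V\le q$ in case I and $D\le x/V$ in case II. As $D\ge V^{1/2}$, for $d$ uniform in $(D,2D]$ the integer $z_d$ takes each value with probability at most $2V^{-1/2}$. By Proposition \ref{prop:key}, each choice of $D$ and $P$ contributes $O((\log H)^{-2})$. There are $O((\log H)^2)$ choices, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Suppose first that $g$ is supported on square-free integers, and that $N\le q^8$ in case I and $N\le x$ in case II. The terms $n\le V_0$ contribute $\ll\log V_0\ll\ell^2\log\ell$. In case II, so do the terms with $x/V_0^2<n\le x$.

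To cover the rest, start from $N_0=V_0$ and put $N_{j+1}=\min(N,N_jV)$, where
\[
V=\min(N_j,q)\ \text{ in case I},\qquad V=\min\big(N_j,\sqrt{x/N_j}\big)\ \text{ in case II}.
\]
Stop when $N_j\ge N$, or in case II when $x/N_j<V_0^2$. Proposition \ref{prop:range} applies to each interval $(N_j,N_{j+1}]$. Every step but the last squares $N_j$, multiplies it by $q$, or replaces $x/N_j$ by its square root. So there are $O(\ell)$ steps, and the whole sum is $\ll\ell^2\log\ell$.

For general $g$, write $n=n_1n_2$ with $n_1$ square-free, $n_2$ square-full and $(n_1,n_2)=1$. For fixed $n_2$ the sum over $n_1$ is of the kind just treated, with $a\overline{n_2}$ in place of $a$, or $x/n_2$ in place of $x$. The sum of $1/n_2$ converges. Taking $H=q$ or $H=x$, and recalling that $\ell\ll\log\log H$, we obtain the theorem.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec:one}

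It suffices to prove each part for the function $F$ of Lemma \ref{lem:LOS}.

\begin{proof}[Proof of Part 1]
We must bound $F_{q^8}(k)$. When $\beta(n)=1/n$, this is part 1 of Theorem \ref{thm4} with $g=1$. When $\beta(n)=\mathfrak S\,b(n)$, we use \eqref{conv} to write
\[
F_{q^8}(k)=-\mathfrak S\sum_{\substack{u\le q^8\\(u,q)=1}}h(u)\sum_{\substack{v\le q^8/u\\(v,q)=1}}\frac1v\,\psi\Big(\frac{k\overline u\,\overline v}{q}\Big),
\]
and apply the same estimate to each inner sum.
\end{proof}

\begin{proof}[Proof of Parts 2 and 3]
Part 3 is the case $x=\log\log q-A$ of Part 2. For Part 2 we carry out the averaging argument of \cite[Section 5]{LOS} directly $\pmod q$, which avoids the restriction on the range that comes from high moments.

Let $Y_0\le Y\le\frac1{10}\log q$, where $Y_0$ is a large constant. Let $Q$ be the least common multiple of the natural numbers up to $Y$, so that $e^{Y/2}\le Q\le e^{1.1Y}\le q^{0.11}$. Put $B=Q^2$ and $J=\lfloor(q-1)/Q\rfloor$.

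For $n\le B$ and $1\le j\le J$, formula \eqref{recip} gives $\psi(Qj\overline n/q)=\psi(\lambda_qQj/n)+O(1/n)$. The mean of $\psi(\lambda_qQj/n)$ over any $n$ consecutive values of $j$ is $-(n,Q)/(2n)$. Since $\beta\ge0$, it follows that
\[
\frac1J\sum_{j\le J}F_B(Qj)=\sum_{n\le B}\beta(n)\Big(\frac{(n,Q)}{2n}+O\Big(\frac1n+\frac nJ\Big)\Big)\ge\frac12\sum_{n\mid Q}\beta(n)-O(1).
\]
For either choice of $\beta$,
\[
\sum_{n\mid Q}\beta(n)=\big(1+O(Y^{-1/2})\big)\prod_{p\le Y}\Big(1-\frac1p\Big)^{-1}=e^\gamma\log Y+O(1).
\]
Also $F_B(k)\ll\log B\ll Y$ for every $k$. Hence, for a suitable constant $A_2$, there are $\gg J/Y\gg q/(QY)$ values of $j\le J$ with $F_B(Qj)\ge\frac{e^\gamma}{2}\log Y-A_2+1$.

By Lemma \ref{lem:LOS}, the number of $k$ with $|F(k)-F_B(k)|>1$ is $\ll qB^{-3/4}=qQ^{-3/2}$. If $Y_0$ is large enough, we are left with at least $qe^{-2Y}$ residue classes $k$ satisfying
\[
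F(k)\ge\frac{e^\gamma}{2}\log Y-A_2.
\]
Part 2 follows on taking $Y=A_3e^x$, with $A_3$ a large constant.
\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{sec:three}

Let $f(n)=\sum_{uv=n}g(u)v$. Then $f=\phi$ when $g=\mu$, and $f=\sigma$ when $g=1$. Since $\sum_{v\le t}v=\frac12t^2-t\psi(t)+O(1)$, we have
\[
\sum_{n\le x}f(n)=\frac{x^2}{2}\sum_{u=1}^\infty\frac{g(u)}{u^2}-x\sum_{u\le x}\frac{g(u)}{u}\psi\Big(\frac xu\Big)+O(x).
\]
The infinite series equals $6/\pi^2$ in the first case and $\pi^2/6$ in the second. Part 2 of Theorem \ref{thm4} bounds the remaining sum, and Theorem \ref{thm3} follows. \qed

\end{document}
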